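# Free summands of stably free modules of arbitrary type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a commutative Noetherian ring of dimension at most $d$, and let $P\oplus R^{n-m}\cong R^n$. We find all $(n,m,d,j)$ for which $P$ must have a free summand of rank $j$. No ground field is assumed, and the answer is the same in every characteristic. Gant and Williams treated the case $n=m+1$ over certain fields of characteristic $0$.

In particular, for $2\le m<d$, all stably free modules of rank $m$ in dimension $d$ have a nonzero free summand exactly when the James number $b_{d-m+2}$ divides $m-1$.

## 1. Introduction

All rings are commutative. A module $P$ over a ring $R$ is *stably free of type $(n,m)$* if $P\oplus R^{n-m}\cong R^n$. Its free summands are governed by the James numbers $b_q$, whose valuations are
$$v_p(b_q)=\max\Big\{a+v_p(a)\ \Big|\ 1\le a\le \tfrac{q-1}{p-1}\Big\},$$
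an empty maximum being $0$. Thus $b_2=2$, $b_3=b_4=24$ and $b_5=b_6=2880$. For type $(n,n-1)$ the following is known.

**Theorem** (Raynaud, Gant–Williams). *All stably free modules of type $(n,n-1)$ over $\overline{\mathbb Q}$-algebras have a free summand of rank $r-1$ if and only if $b_r\mid n$.*

Necessity is due to Raynaud [20]. Gant and Williams proved sufficiency in [14] for $r=3$, over $\mathbb Q$, and for $r=4$, over certain larger fields. The general case is in [15].

For $n\ge m+2\ge 4$ the known results are negative. The universal module of type $(n,m)$ has no nonzero free summand in characteristic $0$, by a theorem of Suter [22]. Gant [13] proved the same in all characteristics unless $m\equiv1\pmod{24}$. Universal modules, however, live over rings of large dimension. At the other extreme, Bass [9] proved that a stably free module is free when its rank exceeds the dimension.

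We settle the whole range. The following is Theorem 7.1.

**Theorem.** *Let $1\le j\le m<n$ with $m\ge2$, let $0\le d\le\infty$, and put $e=\min(d,n-1)$. Every stably free module of type $(n,m)$ over every Noetherian ring of dimension at most $d$ has a free summand of rank $j$ if and only if one of the following holds:*

* **(a)** $d<m$;
* **(b)** $e=m$ *and* $b_{j+1}\mid m+1$;
* **(c)** $e>m$, $j=1$, $d\le 2m$ *and* $b_{e-m+2}\mid m-1$.

*In all other cases there is a counterexample over a regular domain containing an algebraically closed field of any prescribed characteristic.*

Case (a) is Bass's theorem. Case (b) contains the splitting theorems of [14] and [15], with no hypothesis on the ring. The principal additions are case (c) and the fact that the list is complete in each dimension.

**Example 1.1.** Every stably free module of rank $25$ over a Noetherian ring of dimension $27$ has a free summand of rank $1$, and this fails in dimension $28$. For modules of type $(27,25)$ or $(28,25)$ it holds up to dimension $50$, and fails in dimension $51$.

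### Geometry

Put $s=n-m$. Modules of type $(n,m)$ come from points of a Stiefel variety $V_s$, and free summands of rank $j$ correspond to lifts along $V_{s+j}\to V_s$. We show that, for rings of dimension at most $2m$, one may replace $V_s$ by $\mathbb G_m\wedge\mathbb P^{n-1}/\mathbb P^{m-1}$. The problem becomes one of splitting a stunted projective space. In case (b) the top cell splits off, and in case (c) the bottom cell does.

### Method

The splittings follow the topological arguments of Atiyah [7] and Adams–Walker [3]. They use the power maps on line bundles introduced by Adams [1], which appear motivically in [4]. We only ever precompose with these maps, so we need no suspension theorem and can work over $\mathbb Z$.

For the counterexamples, a variant of a construction of Claborn [10] lowers the dimension of the universal ring without losing the obstructions in low degrees. Adams operations then detect these obstructions, as in [8], [2] and [13].

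### Finiteness hypotheses

Our counterexamples are not constructed as algebras of finite type over a field. We do not determine the answer for such algebras, nor for non-Noetherian rings of finite Krull dimension.

## 2. Conventions and notation

We use the unstable homotopy theory of [18], over $\mathbb Z$ until Section 6. Quotients and pushouts are homotopy colimits, $[-,-]$ denotes pointed homotopy classes, and $T=\mathbb A^1/\mathbb G_m$. For a vector bundle $E$, we write $E^\times$ for the complement of the zero section and $\operatorname{Th}(E)=E/E^\times$.

An *affine bundle* is a torsor under a vector bundle. Its projection is an equivalence, and every quasi-projective scheme has one with affine total space. We use three further results.

* **Purity** [18, §3, Theorem 2.23]. For a smooth closed pair $Z\subset M$, the quotient $M/(M\setminus Z)$ is the Thom space of the normal bundle, naturally for transverse maps.
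* **Gluing** [18, §3, Theorem 2.21]. A motivic space over a finite-dimensional Noetherian scheme is contractible if its pullbacks to a closed subscheme and to the open complement are contractible.
* **Representability** [6, Theorems 5.2.1 and 5.2.3]. Let $Z$ be smooth and affine over $\mathbb Z$ or a field. Vector bundles on $Z\times\mathbb A^i$ are pulled back from $Z$, and rank-$m$ bundles on $Z$ are classified by homotopy classes of maps $Z\to B\mathrm{GL}_m$.

The last result and Zariski descent give the following.

**(2.1)** If $Z$ is smooth, $Z'\to Z$ is a vector bundle, and $E$ is a vector bundle on $Z'$, then restriction to the zero section gives equivalences $(E|_Z)^\times\to E^\times$ and $\operatorname{Th}(E|_Z)\to\operatorname{Th}(E)$.

We also use the calculation of Atiyah and Todd [8].

**(2.2)** For $c\in\mathbb Z$, the series $(X/\log(1+X))^c$ is integral modulo $X^q$ if and only if $b_q\mid c$.

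The listed values of $b_q$ and the bound $b_q\ge2^{q-1}$ show that $b_q\ge q^2+2$ for $q\ge3$.

## 3. Stiefel varieties

### 3.1. Definitions

Fix $n$. Let $V_r$ be the scheme of $n\times r$ matrices of rank $r$. For $r'\le r$, the map $V_r\to V_{r'}$ retains the first $r'$ columns. Throughout, $s=n-m$. The $R$-modules of type $(n,m)$ are the cokernels of the matrices in $V_s(R)$.

**Lemma 3.1.** *Let $Y\subset V_s$ be open, and suppose the inclusion lifts to $V_{s+j}$ up to homotopy. Then the cokernel of every $A\in Y(R)$ has a free summand of rank $j$. The same holds over a base field.*

*Proof.* On $V_{s+j}$, the universal cokernel from $V_s$ has a trivial subbundle of rank $j$. This splits off on an affine bundle with affine total space, so $Y\to B\mathrm{GL}_m$ factors through $B\mathrm{GL}_{m-j}$. Choose an affine bundle $\widetilde Y\to Y$ with $\widetilde Y$ affine. By representability, the universal cokernel has the required summand over $\widetilde Y$. Every $R$-point of $Y$ lifts to $\widetilde Y$. ∎

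### 3.2. Stunted projective spaces

Let $J_r$ be the scheme of idempotent $r\times r$ matrices of rank $1$. It is affine, and $q\mapsto\operatorname{im}q$ makes it an affine bundle over $\mathbb P^{r-1}$. We embed $\mathbb P^{r-1}$ in $\mathbb P^{n-1}$ by the first $r$ coordinates.

Let $D_r\subset J_n\times\mathbb A^1$ be the complement of $\{(q,0)\mid \operatorname{im}q\in\mathbb P^{r-1}\}$. The first $r$ columns of $1-q+\lambda q$ define a map
$$f_r:\mathcal S_r=D_r/(J_n\times1)\longrightarrow V_r .$$
The inclusions $D_r\subset D_{r'}$ give maps $\mathcal S_r\to\mathcal S_{r'}$ covering $V_r\to V_{r'}$.

Cover $D_r$ by the open sets $\{\lambda\ne0\}$ and $\{\operatorname{im}q\notin\mathbb P^{r-1}\}$. This gives
$$\mathcal S_r\simeq\mathbb G_m\wedge\frac{\mathbb P^{n-1}}{\mathbb P^{n-1}\setminus\mathbb P^{r-1}}\simeq\mathbb G_m\wedge\operatorname{Th}\big(\mathcal O_{\mathbb P^{r-1}}(1)^{\oplus(n-r)}\big).\tag{3.1}$$
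In these terms, $\mathcal S_r\to\mathcal S_{r-a}$ collapses the part of the Thom space over
$$U_a=\mathbb P^{r-1}\setminus\mathbb P^{r-1-a}.$$

Over a field, Gant [13] proved that $f_s$ is $(2m-1)$-connected for $m\ge2$. The next proposition is a substitute over $\mathbb Z$.

**Proposition 3.2.** *Let $m\ge1$. There is an open subscheme $Y\subset V_s$ whose inclusion factors through $f_s$ up to homotopy, such that:*

1. *over every field, $Y$ has a rational point and its complement has codimension at least $2m+1$;*
2. *if $s=1$, then $Y=V_1$.*

*Proof.* Write $V=V_s$. Write its points as $A=\binom BC$, with $B$ of size $s\times s$, and put $A_0=\binom10$.

*Step 1: the open set.* At a geometric point $A$, call a line in $\mathbb A^s$ *bad* if it is preserved by $B$ and killed by $C$. Let $N(A)=\bigcap_{i<s}\ker CB^i$, the largest $B$-invariant subspace of $\ker C$. Let $V^c\subset V$ be the open set where $\dim N(A)\le c$.

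Let $\Pi$ be the projective space of hyperplanes $F\subset\mathbb A^s$. The pairs $(A,F)$ such that $F$ contains no bad line form an open set $\Omega\subset V\times\Pi$. Fix a coordinate hyperplane $F_0$, and put
$$U=\{A\mid(A,F_0)\in\Omega\},\qquad Y=U\cup V^1 .$$
Assertion 2 is clear. To get a rational point of $V^0$, take $B$ to be a cyclic permutation matrix and let $C$ have a row $(1,0,\dots,0)$.

If $A\notin Y$, there are a bad line $l\subset F_0$ and a $B$-invariant plane in $\ker C$ containing $l$. Such flags form a family of dimension $2s-4$. Each imposes $(s-1)+(s-2)+2m$ independent linear conditions on $A$. This proves assertion 1.

*Step 2: a pushout.* Let $\mathcal Y$ be the pushout of $V^0\leftarrow V^0\times\Pi\to\Omega$, viewed first as a motivic space over the base $V$. It is contractible over $V^0$.

Over the reduced scheme $V^1\setminus V^0$, the spaces $N(A)$ form a line subbundle and are the only bad lines. There $\mathcal Y$ restricts to $\Omega$, which is locally a product with $\mathbb A^{s-1}$. By gluing, $\mathcal Y$ is contractible over $V^1$.

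The hyperplane $F_0$ gives a section of $\mathcal Y$ over $U$, which therefore extends to $Y$ by Zariski descent. Forgetting the base, we find that $Y\to V$ factors through $\mathcal Y\to V$.

*Step 3: a linear homotopy.* Put $A_t=(1-t)A_0+tA$. A nonzero vector in $\ker A_t$ spans a bad line. So $A_t$ is injective if $A\in V^0$, and is injective on $F$ if $(A,F)\in\Omega$. Define
$$\mathcal E=\{(A,F,t,A')\in\Omega\times\mathbb A^1\times V\mid A'|_F=A_t|_F\},$$
$$E=\{(F,A')\in\Pi\times V\mid A'|_F=A_0|_F\}.$$
Then $\mathcal E$ is an affine bundle over $\operatorname{Hom}(\mathcal O^s/F,\mathcal O^n/A_tF)^\times$. By (2.1), the inclusion of the fibre $\mathcal E_0$ at $t=0$ is an equivalence.

Consider the following pushouts, where the right-hand arrows set $A'=A_t$ or $A'=A_0$:
$$\begin{array}{rccccc}\mathcal Y':&V^0\times\mathbb A^1&\leftarrow&V^0\times\Pi\times\mathbb A^1&\to&\mathcal E,\\ \mathcal Y'':&V^0&\leftarrow&V^0\times\Pi&\to&\mathcal E_0,\\ E/\Pi:&*&\leftarrow&\Pi&\to&E.\end{array}$$
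Each maps to $V$ by $A'$. Over $V$ we have maps
$$\mathcal Y\to\mathcal Y'\xleftarrow{\ \simeq\ }\mathcal Y''\to E/\Pi,$$
the first given by $t=1$ and $A'=A$. Hence $Y\to V$ factors through $E/\Pi$.

*Step 4: comparison with $f_s$.* Let $\widetilde E$ consist of the triples $(q,\lambda,y)$, where $q\in J_s$, $\lambda\in\mathbb A^1$, and $y$ is an $m\times s$ matrix with $yq=y$ and $(\lambda,y)\ne0$. Map $\widetilde E$ to $E$ by
$$F=\ker q,\qquad A'=\binom{1-q+\lambda q}{y}.$$
This is a map of affine bundles over $\operatorname{Hom}(\mathcal O^s/F,\mathcal O^n/A_0F)^\times$. On $J_s=\{\lambda=1,\ y=0\}$ it restricts to an affine bundle $J_s\to\Pi$. So $\widetilde E/J_s\simeq E/\Pi$.

Replacing the lower block $y$ of $A'$ by $(1-t\lambda)y$ gives a homotopy of maps to $V$ that is constant on $J_s$. It ends at
$$(1-\hat q+\lambda\hat q)A_0,\qquad\text{where }\ \hat q=\begin{pmatrix}q&0\\-y&0\end{pmatrix}\in J_n .$$
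This map factors through $f_s$. ∎

### 3.3. General position

**Lemma 3.3.** *Let $R$ be Noetherian of finite dimension and let $Z\subset\mathbb A^N_R$ be closed. Suppose each fibre $Z_{\mathfrak p}$ omits a rational point, and is empty or of codimension greater than $\dim R/\mathfrak p$. Then some section of $\mathbb A^N_R$ misses $Z$.*

*Proof.* For a point $z$ over $\mathfrak p$, put $\delta(z)=\dim R/\mathfrak p+\operatorname{trdeg}_{\kappa(\mathfrak p)}\kappa(z)$. The codimension hypothesis says that $\delta<N$ on $Z$. By the dimension inequality [16, Theorem 15.5], $\delta$ strictly decreases under proper specialization. We use induction on $N$, the case $N=0$ being clear.

Let $Z$ be defined by polynomials of degree at most $D$. Only finitely many primes have a residue field of a given finite order $q$, because $R/(a^q-a\mid a\in R)$ is Artinian. Let $S$ be the finite set of primes with finite residue field that either lie under a generic point of $Z$ or have residue field of order at most $D$.

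For each prime in $S$, choose a rational point outside $Z$. The elements $a\in R$ reducing to the last coordinates of these points form a coset of an ideal of finite index. If a generic point $z$ of $Z$ lies over $\mathfrak p\notin S$, the set of $a$ with $t_N(z)=a$ is empty or a coset of $\mathfrak p$, which has infinite index. No group is a finite union of cosets of subgroups of infinite index [19]. So we may choose $a$ in the first coset and in none of the others.

Put $Z'=Z\cap\{t_N=a\}$. A point of $Z'$ is either not generic in $Z$, or lies over $S$, where the fibres of $Z'$ are proper subsets of $\mathbb A^{N-1}$. Thus $\delta<N-1$ on $Z'$. Each fibre of $Z'$ omits a rational point: over $S$ by construction, and elsewhere because the residue field has more than $D$ elements. The induction hypothesis applies to $Z'$. ∎

**Proposition 3.4.** *Over a Noetherian ring $R$ of dimension at most $2m$, every module of type $(n,m)$ is the cokernel of a matrix in $Y(R)$.*

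*Proof.* By Gaussian elimination, some product of elementary matrices with variable entries defines a morphism $\epsilon:\mathbb A^M\to\mathrm{SL}_n$ that is surjective on points over every field. Put $\gamma(t)=\epsilon(t_0)\cdots\epsilon(t_{2m})$.

Over a field, $\epsilon$ is flat on a dense open set, and $\gamma$ is flat wherever some $t_i$ lies in that set. So $\gamma$ is flat outside a closed set of codimension at least $2m+1$. The orbit maps $\mathrm{SL}_n\to V_s$ are flat and surjective on rational points.

For $A\in V_s(R)$, Proposition 3.2 now shows that $Z=\{t\mid\gamma(t)A\notin Y\}$ satisfies the hypotheses of Lemma 3.3. Hence $\gamma(t)A\in Y(R)$ for some $R$-point $t$. ∎

## 4. Thom spaces over projective space

Fix $r\ge3$ and a prime $p$. Write $\mathbb P=\mathbb P^{r-1}$ and $J=J_r$. Let $L$ be the pullback of $\mathcal O(1)$ to $J$, and put $X=L-1$. Then $\dim J=2r-1$ and $K_0(J)=\mathbb Z[X]/(X^r)$. Let $\Gamma\subset K_0(J)$ be the subgroup generated by the elements $L^{gi}-L^i$, where $i\in\mathbb Z$ and $g>0$ is prime to $2p$.

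For a bundle $E$ on $J$ and an open set $U\subset\mathbb P$, let $\operatorname{Th}(E|U)$ be the Thom space over the preimage of $U$. Given a pointed motivic space $\mathcal W$, put
$$h_i(U;E)=[S^i\wedge\operatorname{Th}(E|U),\mathcal W].$$

**Definition 4.1.** The pair $(E,a)$ is *split at $p$* if $h_2(\mathbb P;E)_{(p)}\to h_2(U_a;E)_{(p)}$ is surjective for every $\mathcal W$.

### 4.1. Power maps

**Lemma 4.2.** *Let $\mu_g:T\to T$ be induced by $z\mapsto z^g$. If $g$ is odd, then $\mu_g^*$ is invertible on $[S^1\wedge T,\mathcal W]\otimes\mathbb Z[1/g]$.*

*Proof.* Identify $T$ with $(\mathbb P^1,\infty)$. Monic polynomials of equal degree give homotopic maps, so for $g\ge2$ we may replace $z^g$ by $z^{g-1}(z-1)$. This map factors through
$$\mathbb P^1\to\mathbb P^1/(\mathbb P^1\setminus\{0,1\})\simeq T\vee T.$$
Both projections of this pinch map are homotopic to the identity, so it induces addition on $[S^1\wedge T,\mathcal W]$.

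On the first summand, the homotopy $z^{g-1}(tz-1)$, taken on the open set $tz\ne1$, deforms our map to $-z^{g-1}$. On the second summand it deforms likewise to $z-1$.

Let $\tau$ be the involution induced by $z\mapsto-z$. We have shown that $\mu_g^*=\mu_{g-1}^*\tau+1$. For $g=2c+1$ this gives $\mu_g^*=(c+1)+c\tau$, whose product with $(c+1)-c\tau$ is $g$. ∎

**Proposition 4.3.** *Let $E$ and $E_1$ have rank at least $2r$, with $[E_1]-[E]\in\Gamma$. Then $(E,a)$ is split at $p$ if and only if $(E_1,a)$ is.*

*Proof.* By the theorems of Serre and Bass [9], each class in $K_0(J)$ of rank greater than $\dim J$ is represented by a unique bundle, and this bundle has every line bundle as a summand. So we may assume that $E=E'\oplus L^i$ and $E_1=E'\oplus L^{gi}$. The $g$-th power on $L^i$ gives maps $\operatorname{Th}(E|U)\to\operatorname{Th}(E_1|U)$, natural in $U$.

The set $U_{a+1}$ is the union of $U_a$ and a standard chart. Over that chart $J$ is an affine space, so $E'$ and $L$ are trivial there. By excision,
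$$\operatorname{Th}(E|U_{a+1})/\operatorname{Th}(E|U_a)\simeq T^{\wedge(a+\operatorname{rk}E)},$$
and similarly for $E_1$. The map between these quotients is $\mathrm{id}\wedge\mu_g$.

Lemma 4.2, the five lemma and induction from $U_0=\emptyset$ now give isomorphisms $h_c(U_a;E_1)_{(p)}\cong h_c(U_a;E)_{(p)}$ for all $c\ge2$ and $a\le r$. They commute with restriction. ∎

### 4.2. The James numbers

The next lemma is a form of the Adams–Walker calculation [3]. We include a proof because we need it in complex $K$-theory at the prime $2$.

**Lemma 4.4.** *The class $b_rX$ lies in $\Gamma$.*

*Proof.* The group $\Gamma$ has finite index in the ideal $(X)$, since $\psi^g-1$ is triangular with diagonal entries $g^a-1$. So it suffices to work $\ell$-adically for each prime $\ell$.

Put $\Lambda=\mathbb Z_\ell[[X]]$ and $I=X\Lambda$, and let $\Gamma_\ell\subset I$ be the preimage of $\Gamma\otimes\mathbb Z_\ell$. This closed submodule contains $X^r\Lambda$. By continuity it contains $(\psi^g-1)I$ for all $g\in\mathbb Z_\ell^\times$, where $\psi^gL=L^g$.

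The homomorphism $\mathcal L(v)=\ell^{-1}\log(v^\ell/\psi^\ell v)$ takes $\Lambda^\times$ into $\Lambda$ and kills $L$. Put $w=\mathcal L(X/\log L)\in X\mathbb Q_\ell[[X]]$. By (2.2), $b_qw$ is integral modulo $X^q$ for each $q$.

Take $g=1+\ell$ if $\ell$ is odd and $g=5$ if $\ell=2$. The unit $\rho(L)=(L^g-1)/(L-1)$ satisfies $\prod_{\zeta^\ell=1}\rho(\zeta L)=\rho(L^\ell)$, so $\sum_\zeta\mathcal L(\rho)(\zeta L)=0$. This is the condition for $\mathcal L(\rho)$ to equal $\int L^i\,d\mu(i)$, with $\mu$ a $\mathbb Z_\ell$-valued measure supported on $\mathbb Z_\ell^\times$ [11, §§3.3–3.4]. The total mass is the constant term $c=(1-1/\ell)\log g$. Therefore
$$(\psi^g-1)w=\mathcal L(\rho/g)=\int(L^i-1)\,d\mu(i)\equiv cX\pmod{\Gamma_\ell}.$$
Multiplying by $b_r$ gives $cb_rX\in\Gamma_\ell$. If $\ell$ is odd, then $c$ is a unit and we are done.

Let $\ell=2$, so that $c/2$ is a unit. Put $y=L+L^{-1}-2=X^2/L$ and $N=1+\psi^{-1}$. The module $I$ is free over $\mathbb Z_2[[y]]$ on $X$ and $\psi^{-1}X$. Hence $N$ maps $I$ onto $y\mathbb Z_2[[y]]$, with kernel $(1-\psi^{-1})I\subset\Gamma_2$.

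Both $w$ and $\mu$ are invariant under $\psi^{-1}$. So $z=\int_{1+4\mathbb Z_2}(L^i-1)\,d\mu(i)$ satisfies
$$Nz=(\psi^5-1)w,\qquad z\equiv(c/2)X\pmod{\Gamma_2}.$$
It remains to prove that $(\psi^5-1)b_rw\in N\Gamma_2$.

Write $b_rw=\sum c_ay^a$ and $h=\lceil r/2\rceil$. The $c_a$ with $a<h$ are integral, so their terms contribute elements of $N\Gamma_2$. What is left is an integral series
$$(5^{2h}-1)c_hy^h+\cdots.$$
Since $N(Xy^{a-1})=y^a$, the group $N\Gamma_2$ contains $y^a\mathbb Z_2[[y]]$ whenever $2a-1\ge r$. This settles odd $r$.

If $r=2h$, then $N\Gamma_2$ also contains $N(y^h)=2y^h$, so we need only show that the leading coefficient is even. Integrality of $b_{2h+1}w$ modulo $X^{2h+1}$ and the formula for $v_2(b_q)$ give
$$v_2(c_h)\ge v_2(b_{2h})-v_2(b_{2h+1})\ge-2-v_2(h).$$
As $v_2(5^{2h}-1)=3+v_2(h)$, the coefficient is even. ∎

### 4.3. The collapse map

The following construction is Voevodsky's [23, Theorem 2.11]. We check the property we need over $\mathbb Z$.

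**Lemma 4.5.** *There is a bundle $\nu$ on $J$ of class $r^2-rL$ such that $\operatorname{Th}(\nu)\to\operatorname{Th}(\nu)/\operatorname{Th}(\nu|U_{r-1})$ has a pointed homotopy section.*

*Proof.* Embed $M=\mathbb P\times\mathbb P^\vee$ in $\overline{\mathbb P}=\mathbb P^{r^2-1}$ as the matrices of rank $1$, with normal bundle $\mathcal N$. The trace-zero hyperplane $\overline H$ meets $M$ transversely in the incidence scheme $H$, and $M\setminus H=J$. Let $\nu$ be the restriction to $J$ of the sum of $\mathcal N$ and the tangent bundle of $\mathbb P^\vee$. Its class is $(r^2-1)-(rL-1)$.

Write $Z^{\mathcal N}$ for the Thom space of the pullback of $\mathcal N$ to $Z$. For open $U\subset\mathbb P$, put
$$F(U)=(U\times\mathbb P^\vee)^{\mathcal N}/(H|_U)^{\mathcal N}.$$
Base change along $J\to\mathbb P$ does not alter $F(U)$. In $J\times\mathbb P^\vee$, the complement of the graph of $J\to\mathbb P^\vee$ is a line bundle whose zero section is the pullback of $H$. So (2.1) and purity give $F(U)\simeq\operatorname{Th}(\nu|U)$, naturally in $U$.

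Choose $x=(x_1,x_2)\in J(\mathbb Z)$ with $U_{r-1}=\mathbb P\setminus x_1$. Purity for $M\subset\overline{\mathbb P}$ gives the first of the maps
$$\overline{\mathbb P}/\overline H\to F(\mathbb P)\to F(\mathbb P)/F(U_{r-1})\to M^{\mathcal N}/(M\setminus x)^{\mathcal N}\simeq\overline{\mathbb P}/(\overline{\mathbb P}\setminus x).$$
By naturality, the composite is the quotient map. It is an equivalence, because $\overline{\mathbb P}\setminus x$ is a line bundle over $\overline H$.

By purity for $x_1\times\mathbb P^\vee\subset M$, the third arrow is the smash product of $T^{\wedge(r-1)}$ with
$$(\mathbb P^\vee)^{\mathcal N}/(H|_{x_1})^{\mathcal N}\to(\mathbb P^\vee)^{\mathcal N}/(\mathbb P^\vee\setminus x_2)^{\mathcal N}.$$
This is an equivalence by (2.1). So the second arrow has a section. ∎

## 5. The existence of free summands

**Proposition 5.1.** *Let $3\le r<n$.*

1. *If $b_r\mid n$, then $\mathcal S_r\to\mathcal S_1$ has a homotopy section.*
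2. *If $b_r\mid n-r$, then $\mathcal S_r\to\mathcal S_{r-1}$ has a homotopy section.*

*Proof.* In both cases $n\ge r^2+2$, so $n-r-2\ge2r$. By Serre's theorem we may write $L^{\oplus(n-r)}=E\oplus\mathcal O^2$.

In case 1, put $a=r-1$ and $E_1=\nu\oplus\mathcal O^{n-r^2-2}$. Then $[E]-[E_1]=nX$, and $(E_1,a)$ is split at every prime by Lemma 4.5.

In case 2, put $a=1$ and $E_1=\mathcal O^{n-r-2}$. Then $[E]-[E_1]=(n-r)X$, and $(E_1,a)$ is split at every prime because $U_1$ is contractible.

By Proposition 4.3 and Lemma 4.4, the pair $(E,a)$ is split at every prime. So $h_2(\mathbb P;E)\to h_2(U_a;E)$ is surjective for all $\mathcal W$. In the cofibre sequence
$$S^2\wedge\operatorname{Th}(E|U_a)\xrightarrow{\ \iota\ }S^2\wedge\operatorname{Th}(E)\xrightarrow{\ \pi\ }\mathcal C,$$
the map $\iota$ therefore has a retraction $\rho$.

The difference $\mathrm{id}-\iota\rho$ is killed by $\iota^*$, so it equals $\sigma\pi$ for some $\sigma$. Then $\pi\sigma\pi=\pi$. The suspension of $\iota$ also has a retraction, so $\pi^*$ is injective and $\pi\sigma=\mathrm{id}$. Finally, (3.1) identifies $\mathcal S_r\to\mathcal S_{r-a}$ with $\mathbb G_m^{\wedge3}\wedge\pi$. ∎

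**Corollary 5.2.** *Let $P$ be an $R$-module of type $(m+s,m)$, where $m\ge2$.*

1. *If $s=1$ and $b_{j+1}\mid m+1$, then $P$ has a free summand of rank $j$.*
2. *If $s\ge2$, $b_{s+1}\mid m-1$, and $R$ is Noetherian of dimension at most $2m$, then $P$ has a free summand of rank $1$.*

*Proof.* Part 1 for $j=1$ is classical: if $\sum a_ia_i'=1$, adjoin to $(a_i)$ the column $(-a_2',a_1',\dots,-a_n',a_{n-1}')$. For $j\ge2$, Proposition 5.1(1) lifts $f_1$ to $V_{j+1}$. Apply Proposition 3.2(2) and Lemma 3.1.

In part 2, Proposition 5.1(2) with $r=s+1$ lifts $f_s$ to $V_{s+1}$. Apply Propositions 3.2 and 3.4 and Lemma 3.1. ∎

Part 1 extends to vector bundles on any scheme, by passing to the ring of global functions.

## 6. The nonexistence of free summands

We now work over a countable algebraically closed field $k$ of any characteristic, and assume $m\ge2$.

### 6.1. Lowering the dimension

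**Lemma 6.1.** *Let $R_0$ be a smooth $k$-domain and let $1\le d<\infty$. There is a chain $R_0\subset R_1\subset\cdots$ such that:*

1. *$\operatorname{Spec}R_{i+1}$ is an affine bundle over the complement of a closed set of codimension greater than $d$ in $\operatorname{Spec}R_i$;*
2. *$R=\bigcup R_i$ is a regular Noetherian domain of dimension at most $d$.*

*Proof.* At each stage, take an ideal $(a_1,\dots,a_c)$ of height greater than $d$, possibly the unit ideal, and put
$$R_{i+1}=R_i[z_1,\dots,z_c]/(a_1z_1+\dots+a_cz_c-1).$$
Each $R_i$ has countably many ideals, and heights do not decrease under flat extension. So we can arrange that every ideal of height greater than $d$ in any $R_i$ generates the unit ideal of $R$.

Let $\mathfrak p\subset R$ be prime and put $\mathfrak p_i=\mathfrak p\cap R_i$. The heights of the $\mathfrak p_i$ are nondecreasing and at most $d$, so they are eventually constant, equal to $h$ say. By property 1, $\mathfrak p_iR_{i+1}$ is a prime of the same height as $\mathfrak p_i$. Hence $\mathfrak p=\mathfrak p_iR$ for large $i$.

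Every prime of $R$ is thus finitely generated, so $R$ is Noetherian by Cohen's theorem. The ideal $\mathfrak pR_{\mathfrak p}$ is generated by $h$ elements, and has height at least $h$ by flatness. So $R_{\mathfrak p}$ is regular of dimension $h\le d$. ∎

Apply the lemma with $\operatorname{Spec}R_0$ an affine bundle over $V_s$. Write $P(n,m,d)$ for the pullback to $R$ of the universal cokernel.

For a motivic space $\mathcal X$, write $\operatorname{cd}\mathcal X\le d$ if $H^q(\mathcal X;\mathbf M)=0$ for all $q>d$ and all strictly $\mathbb A^1$-invariant sheaves $\mathbf M$. The reduced cohomology of $S^i\wedge\mathbb G_m^{\wedge c}$ is concentrated in degree $i$ [17]. It follows that
$$\operatorname{cd}\mathcal S_s\le n-1,\qquad\operatorname{cd}V_2\le2n-3.\tag{6.1}$$
Indeed, $\mathcal S_s$ has a filtration with quotients $\mathbb G_m\wedge T^{\wedge i}$ for $m\le i<n$. Column reduction stratifies $V_2$ by schemes $\mathbb G_m^2\times\mathbb A^i$ with trivial normal bundles, of codimension at most $(n-1)+(n-2)$.

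**Proposition 6.2.** *Suppose $P(n,m,d)$ has a free summand of rank $j<m$. Then every map $\mathcal X\to V_s$ with $\operatorname{cd}\mathcal X\le d$ lifts to $V_{s+j}$ up to homotopy.*

*Proof.* The summand is defined over some $R_i$, so $Z=\operatorname{Spec}R_i\to V_s$ lifts to $V_{s+j}$. Cohomology with supports vanishes below the codimension of the support [17, Chapter 5]. Hence $H^q(V_s,Z;\mathbf M)=0$ for $q\le d$.

The map $V_{s+j}\to V_s$ is a homotopy pullback of $B\mathrm{SL}_{m-j}\to B\mathrm{SL}_m$, a map of $\mathbb A^1$-simply connected spaces. By [5, Theorem 6.1.1], $V_{s+j}$ is therefore the limit of a tower
$$\cdots\to\mathcal E_2\to\mathcal E_1\to\mathcal E_0=V_s,$$
where $\mathcal E_q$ is the fibre of a map $\mathcal E_{q-1}\to K(\mathbf M_q,q+1)$ with $\mathbf M_q$ strictly $\mathbb A^1$-invariant.

The obstructions to extending the lift from $Z$ to $V_s$ lie in $H^{q+1}(V_s,Z;\mathbf M_q)$. So $\mathcal E_{d-1}\to V_s$ has a section, and $\mathcal X$ lifts to $\mathcal E_{d-1}$. The remaining obstructions lie in $H^{q+1}(\mathcal X;\mathbf M_q)$ with $q\ge d$, and these groups vanish. ∎

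### 6.2. The divisibility conditions

We use the representable $K$-theory of motivic spaces, with its products and $\lambda$-operations [21].

**Proposition 6.3.** *Suppose $f_s$ lifts to $V_{s+j}$ up to homotopy, where $j\ge1$. Then $b_{s+1}\mid m-1$. If $s=1$, then also $b_{j+1}\mid m+1$.*

*Proof.* Let $E=\mathcal O(1)^{\oplus n}$ on $\mathbb P^{r-1}$. Restricting a matrix to a line gives a map $V_r\times\mathbb P^{r-1}\to E^\times$ over $\mathbb P^{r-1}$. A map $\mathcal X\to V_r$ thus induces $\Sigma\mathcal X\wedge\mathbb P^{r-1}_+\to\operatorname{Th}(E)$, where $\Sigma\mathcal X$ is the cofibre of $\mathcal X\to*$. Let $\theta_r(\mathcal X)$ be the pullback of the Koszul Thom class. It is natural in $\mathcal X$ and compatible with decreasing $r$.

By (3.1), Bott periodicity and the projective bundle formula,
$$\widetilde K_0(\Sigma\mathcal S_s\wedge\mathbb P^{r-1}_+)=(X_1^m)\subset\mathbb Z[X_1,X_2]/(X_1^n,X_2^r).$$
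Here $X_1$ and $X_2$ are the classes $\mathcal O(-1)-1$ on $\mathbb P^{n-1}$ and $\mathbb P^{r-1}$, and the inclusion is induced by $\mathcal S_n\to\mathcal S_s$. The second Adams operation on the left corresponds to $2\psi^2$ on the right. It multiplies the Thom class by $(2+X_2)^n$, so
$$2\psi^2\theta=(2+X_2)^n\theta .$$
Working rationally, put $x_i=-\log(1+X_i)$ and $\beta=X_2/\log(1+X_2)$. The equation says that $\beta^{-n}\theta$ is homogeneous of degree $n-1$ in $x_1,x_2$.

We have $\Sigma\mathcal S_n\simeq(J_n\times\mathbb A^1)/D_n$. The section $(q,\lambda,l)\mapsto(1-q+\lambda q)|_l$ of $E$ vanishes transversely along $\{\lambda=0,\ l=\operatorname{im}q\}$. So $\theta_n(\mathcal S_n)$ is the class of the diagonal of $\mathbb P^{n-1}\times\mathbb P^{n-1}$. Its lowest homogeneous part is the cycle class of the diagonal, and therefore
$$\theta_n(\mathcal S_n)=\beta^n\sum_{i<n}x_1^{n-1-i}x_2^i .$$

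The given lift defines a class $\theta_{s+j}(\mathcal S_s)$, which agrees with $\theta_n(\mathcal S_n)$ modulo $X_2^s$ and is divisible by $X_1^m$. Homogeneity forces
$$\theta_{s+j}(\mathcal S_s)=\beta^n\sum_{i<s}x_1^{n-1-i}x_2^i .$$
Both classes are integral, and modulo $X_2^{s+1}$ they differ by $\pm x_1^{m-1}X_2^s$. So $(x_1/X_1)^{m-1}$ is integral modulo $X_1^{s+1}$.

If $s=1$, the second class is $\pm\beta^nX_1^{n-1}$, so $\beta^n$ is integral modulo $X_2^{j+1}$. Both conclusions now follow from (2.2). ∎

### 6.3. The bound $d\le2m$

In characteristic $0$ the next result follows from Suter's theorem [22]. The proof combines Eckmann's passage from a vector product to a multiplication on a sphere [12] with the Hopf invariant argument of Adams and Atiyah [2].

**Proposition 6.4.** *If $n\ge4$, then $V_3\to V_2$ has no homotopy section.*

*Proof.* Suppose it has one. Put $N=n+1$ and $S=\mathbb A^N\setminus0$. Let $Q$ be the quadric $aa'+x'x=1$, where $a,a'$ are scalars, $x$ is a column of length $n$, and $x'$ is a row. The projection $(a,x):Q\to S$ is an equivalence.

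Use coordinates $b,b',y,y'$ on a second copy of $Q$, and put $\delta=(x'x)(y'y)-(x'y)(y'x)$. Where $\delta\ne0$, the columns $x,y$ are independent, and Lemma 3.1 supplies a third independent column $z$. After multiplication by a power of $\delta$, the column $z$ is regular on $Q\times Q$ and vanishes where $\delta=0$. Define
$$\mu=(ab-y'x,\ ay+b'x+z).$$
This is nonzero where $\delta\ne0$, by independence. It is nonzero where $\delta=0$, because
$$(a'b'-x'y)(ab-y'x)+(bx'+a'y')(ay+b'x)=1-\delta .$$
So $\mu$ maps $Q\times Q$ to $S$. Fixing either argument at the point $a=a'=1$, $x=0$, $x'=0$ gives the projection $Q\to S$.

Let $CQ$ be the simplicial cone. The Hopf construction on $\mu$ is a map
$$(CQ\times Q)\cup(Q\times CQ)\to C_+S\cup C_-S=\Sigma S .$$
Attach $CQ\times CQ$ to $\Sigma S\simeq T^{\wedge N}$ along it. The resulting space $\mathcal C$ has $\mathcal C/\Sigma S\simeq T^{\wedge2N}$, so there is an exact sequence
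$$k^\times\to\mathbb Z\to\widetilde K_0(\mathcal C)\to\mathbb Z\to0 .$$
The first map is zero, since $k^\times$ is divisible. Let $v$ be the image of a generator on the left, and let $u$ lift a generator on the right.

The class $u$ lifts to the relative groups for $(\mathcal C,C_+S)$ and $(\mathcal C,C_-S)$. As $\mu$ is an equivalence on each axis, these lifts pull back to generators for $(CQ\times CQ,CQ\times Q)$ and $(CQ\times CQ,Q\times CQ)$. Their product generates $\widetilde K_0(T^{\wedge2N})$, so $u^2=\pm v$.

Write $\psi^2u=2^Nu+c_2v$ and $\psi^3u=3^Nu+c_3v$. The integer $c_2$ is odd, because $\psi^2u\equiv u^2\pmod2$. The relation $\psi^2\psi^3=\psi^3\psi^2$ gives
$$3^N(3^N-1)c_2=2^N(2^N-1)c_3 .$$
Hence $N\le v_2(3^N-1)\le v_2(N)+2$, which is false for $N\ge5$. ∎

## 7. The main result

**Theorem 7.1.** *Let $1\le j\le m<n$ with $m\ge2$, let $0\le d\le\infty$, and put $e=\min(d,n-1)$. Let $k$ be a countable algebraically closed field. The following are equivalent.*

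1. *Every module of type $(n,m)$ over a Noetherian ring of dimension at most $d$ has a free summand of rank $j$.*
2. *The same holds over regular Noetherian domains of dimension at most $d$ containing $k$.*
3. *Either* (a) *$d<m$; or* (b) *$e=m$ and $b_{j+1}\mid m+1$; or* (c) *$e>m$, $j=1$, $d\le2m$ and $b_{e-m+2}\mid m-1$.*

*Proof.* (3 ⇒ 1). Stably free modules of rank greater than $d$ are free [9]. This settles (a), and shows in the other cases that the module has type $(e+1,m)$. Apply Corollary 5.2 with $s=e+1-m$.

(1 ⇒ 2). This is immediate.

(2 ⇒ 3). Suppose $d\ge m$. A module of type $(n',m)$ with $n'\le n$ also has type $(n,m)$, so statement 2 applies to $P(n',m,d')$ whenever $n'\le n$ and $d'\le d$.

First use $P(m+1,m,m)$. By (6.1) and Propositions 6.2 and 6.3, we have $b_{i+1}\mid m+1$ for $i=\min(j,m-1)$. Since $b_m\nmid m+1$, this forces $j<m$ and $b_{j+1}\mid m+1$. If $e=m$, we are in case (b).

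Suppose $e>m$. The same results applied to $P(e+1,m,e)$ give $b_{e-m+2}\mid m-1$. In particular $24\mid m-1$, so $24\nmid m+1$ and $j=1$.

Finally, if $d\ge2m+1$, then statement 2 applies to $P(m+2,m,2m+1)$. By (6.1) and Proposition 6.2, the map $V_3\to V_2$ for matrices with $m+2$ rows has a homotopy section. This contradicts Proposition 6.4. So $d\le2m$, and we are in case (c). ∎
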